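# On the Determinant of the Conformal Laplacian in Dimension Three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the round sphere is the unique global maximum of the ζ-regularized determinant of the conformal Laplacian among all closed connected conformal three-manifolds of nonnegative Yamabe type. The proof identifies the local density of the determinant with a mass in dimension five.

**Contents.** 1 Introduction. 2 Generalities. 3 Main results.

## 1 Introduction

In [On] and [OPS], Onofri and Osgood, Phillips and Sarnak showed that the round metric maximizes the determinant of the Laplacian on $S^2$ at fixed area. Branson, Chang and Yang [BCY] solved the corresponding problem for the conformal Laplacian $Y$ in the round conformal class of $S^4$. These results rest on explicit formulas for the change of the determinant within a conformal class.

In odd dimensions $\det Y$ is a conformal invariant [BØ, PR], so one has to compare different conformal classes, and no such formula is available. Okikiolu [Ok] computed the second variation and proved that the round metric on $S^3$ is a *local* maximum of $\det Y$. Møller and Ørsted [MØ] derived the Hessian from representation theory. The recent survey [Ør, Thm. 15] records the same local statement, and we know of no global one. In physics $\frac12\log\det Y$ is the free energy of a conformally coupled scalar field. For general conformal field theories the round sphere is a local extremum of the free energy, but it need not be a global one [BBV].

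In this paper we show that Okikiolu's maximum is global on the whole set where $Y\ge0$, even if the manifold is allowed to vary. For every closed connected three-manifold $(M,g)$ with $Y_g\geq 0$,

$$\log\det Y_g\ \le\ E:=\frac{\log 2}{4}-\frac{3\,\zeta_R(3)}{8\pi^2}=0.1276\ldots,\tag{1.1}$$

with equality exactly for the conformal class of the round sphere (Theorem 3.3). We also find the supremum of $\det Y$ over the metrics with $Y\ge0$ on $S^1\times S^2$, and we bound the determinant of the Laplace–Beltrami operator for metrics of nonnegative scalar curvature. We do not treat $Y$ when it has negative eigenvalues (see the end of Section 3.1).

Two steps of the method have counterparts in the work of Lesch and Tolksdorf [LT] on boundary value problems on an interval. They write $\zeta'(0)$ as a regularized integral of $\operatorname{Tr}(L+z)^{-1}$ over $z>0$. They then evaluate variations of the determinant on the diagonal of the resolvent kernel. We apply analogues of both steps pointwise on $M$. If $z=|\xi|^2$ with $\xi\in\mathbb R^2$, the integral over $z$ becomes the constant term of a Green kernel on $M\times\mathbb R^2$. For one particular potential this constant is a mass, and the positive mass theorem in dimension *five* determines its sign (Proposition 3.1). A conformal change then gives (1.1) for all operators close to $Y$ (Theorem 3.2), and the variation formula settles the case of equality.

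That two extra flat dimensions turn an effective action into a propagator is a familiar device in quantum field theory. The description of the mass as a local zeta value is also known, see [Lu]. Blowing up a metric by a Green function goes back to Schoen [Sc1]. To our knowledge, the use of the five-dimensional mass to bound a determinant is new.

Section 2 collects the facts on determinants and masses that we need. The results are stated and proved in Section 3.

## 2 Generalities

### 2.1 Regularized limits and integrals

We follow [LT, Sec. 2.1]. If $f(r)=\sum_{\alpha<0}c_\alpha r^\alpha+c_0+o(1)$ as $r\to0+$, with a finite sum, we put $\operatorname{LIM}_{r\to0}f(r):=c_0$. The regularized integral over $(0,\infty)$ extends the ordinary one and assigns the value $0$ to every power of the variable.

Manifolds are connected, and metrics and potentials are smooth and real. We write $\Delta\ge0$ for the Laplacian and $R$ for the scalar curvature.

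Let $L=\Delta+q>0$ on a closed three-manifold $(M,g)$, and let $p_t(x,y)$ be its heat kernel. We write

$$p_t(x,x)=(4\pi t)^{-3/2}\bigl(1+a(x)\,t\bigr)+\rho_t(x),\qquad a=\frac R6-q .\tag{2.1}$$

Then $\rho_t=O(t^{1/2})$ as $t\to0$ (see [G]) and $\rho_t=O(t^{-1/2})$ as $t\to\infty$. Hence we can define

$$m_L(x):=\int_0^\infty\bigl(p_t(x,x)-(4\pi t)^{-3/2}\bigr)\,dt,\qquad h_L(x):=\int_0^\infty\rho_t(x)\,\frac{dt}{t}.\tag{2.2}$$

The same definitions apply at interior points of a smooth compact domain $\Omega$, with Dirichlet conditions. In that case we write $h_L^\Omega$.

The function $m_L$ is the regularized diagonal of the kernel $G_L$ of $L^{-1}$:

$$G_L(x,y)=\frac1{4\pi d(x,y)}+m_L(x)+o(1),\qquad y\to x.\tag{2.3}$$

Indeed, by the heat parametrix, $p_t(x,y)-(4\pi t)^{-3/2}e^{-d(x,y)^2/4t}$ is $O(t^{-1/2})$ for $t\le1$, uniformly in $y$ near $x$. It is $O(t^{-3/2})$ for $t\ge1$. So dominated convergence applies to its integral over $t$.

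From (2.1) we obtain

$$m_{L+z}(x)=-\frac{\sqrt z}{4\pi}+\frac{a(x)}{8\pi\sqrt z}+\int_0^\infty e^{-zt}\rho_t(x)\,dt .$$

Thus $h_L(x)$ is the regularized integral of $m_{L+z}(x)$ over $z>0$. The first formula of the next lemma is therefore the three-dimensional form of [LT, Lemma 2.1]. The second corresponds to [LT, Prop. 3.1].

### 2.2 The ζ-regularized determinant

We put $\zeta_L(s)=\operatorname{Tr}L^{-s}$ and $\det L=\exp(-\zeta_L'(0))$. If $L\ge0$ has a kernel, we put $\det L=0$ and write $\det'L$ for the determinant formed with the nonzero eigenvalues.

The conformal Laplacian of $M$ is $Y_g=\Delta+R/8$. For a positive function $\varphi$ and any potential $V$,

$$Y_{\varphi^4g}+\varphi^{-4}V=\varphi^{-5}\,(Y_g+V)\,\varphi .\tag{2.4}$$

In particular, positivity of $Y_g+V$ is preserved under the substitution $(g,V)\mapsto(\varphi^4g,\varphi^{-4}V)$.

**Lemma 2.1.** *Let $L=Y_g+V>0$ on a closed three-manifold, and let $W\in C^\infty(M)$. Then*

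$$\log\det L=-\int_Mh_L\,dv,\tag{2.5}$$

$$\partial_\tau\big|_{\tau=0}\log\det(L+\tau W)=\int_MW\,m_L\,dv,\tag{2.6}$$

$$\det\bigl(Y_{\varphi^4g}+\varphi^{-4}V\bigr)=\det L.\tag{2.7}$$

*Proof.* For $f\in C^\infty(M)$ let $\zeta(f,s)=\operatorname{Tr}(fL^{-s})$. The usual continuation of the Mellin transform gives

$$\Gamma(s)\zeta(f,s)=\int_0^\infty t^{s-1}\int_Mf\rho_t\,dv\,dt,\qquad -\tfrac12<\operatorname{Re}s<\tfrac12 .$$

For $\frac12<\operatorname{Re}s<\frac32$ the same formula holds with $p_t(x,x)-(4\pi t)^{-3/2}$ in place of $\rho_t(x)$. Hence

$$\zeta(f,0)=0,\qquad \partial_s\zeta(f,0)=\int_M fh_L\,dv,\qquad \zeta(f,1)=\int_M fm_L\,dv .$$

Taking $f=1$ gives (2.5).

For the family $L+\tau W$ we have $\partial_\tau\zeta(s)=-s\,\zeta(W,s+1)$ at $\tau=0$. For $\varphi=e^{\tau f}$, the operator (2.4) is similar to $e^{-4\tau f}L$. So for this family $\partial_\tau\zeta(s)=4s\,\zeta_\tau(f,s)$, where $\zeta_\tau(f,s)$ is formed with the operator (2.4).

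Both identities hold for large $\operatorname{Re}s$. They extend meromorphically, since the heat expansion may be differentiated in $\tau$. Differentiating them at $s=0$ gives (2.6) and (2.7). ∎

**Example** (the value is well known, cf. [KPS]). On the unit sphere $S^3$ the operator $\Delta+1-\nu^2$, $0\le\nu<1$, has the eigenvalues $k^2-\nu^2$ with multiplicity $k^2$, $k\ge1$. At $\nu=0$ its log-determinant is $-2\zeta_R'(-2)=\zeta_R(3)/2\pi^2$. Its Green kernel is

$$\frac{\sin\nu(\pi-d)}{4\pi\sin(\pi\nu)\sin d},$$

so $m=-\nu\cot(\pi\nu)/4\pi$. The conformal Laplacian corresponds to $\nu=\frac12$, and (2.6) gives

$$\log\det Y_{S^3}=\frac{\zeta_R(3)}{2\pi^2}+\int_0^{1/2}\pi\nu^2\cot(\pi\nu)\,d\nu=E .\tag{2.8}$$

We shall need three comparison properties of $h_L$.

**Lemma 2.2.** *Let all operators below be positive.*

1. *If $q\le q'$ on $M$ and $q(x)=q'(x)$, then $h_{\Delta+q}(x)\ge h_{\Delta+q'}(x)$. If $x$ is an interior point of $\Omega\subset\Omega'\subset M$, then $h_L^\Omega(x)\le h_L^{\Omega'}(x)\le h_L(x)$.*
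2. *Let $\tilde M\to M$ be a connected covering of finite degree at least two, and let $\tilde x$ lie over $x$. Then $h_L(x)>h_{\tilde L}(\tilde x)$, where $\tilde L$ is the lift of $L$.*
3. *Let $(g_j,q_j)\to(g,q)$ in $C^\infty(\Omega)$, and let $K$ be a compact subset of the interior of $\Omega$. Then*
$$\liminf_{j\to\infty}\int_Kh^\Omega_{L_j}\,dv_j\ \ge\ \int_Kh_L^\Omega\,dv .$$

*Proof.* In 1 and 2 the coefficient $a(x)$ is the same for the operators being compared. So it suffices to compare their heat kernels. For 1 this is the maximum principle. For 2 it follows from $p_t(x,x)=\sum_{\tilde y}\tilde p_t(\tilde x,\tilde y)$, where $\tilde y$ runs over the fibre of $x$ and all terms are positive.

For 3, the Dirichlet heat kernels converge pointwise for each $t>0$, and $a_j\to a$ uniformly. The constant in the parametrix estimate $|\rho_t|\le Ct^{1/2}$, valid on $K$ for $t\le1$, depends only on $K$, $\Omega$, the ellipticity and finitely many derivatives of the coefficients. So it can be chosen independently of $j$. For $t\ge1$, positivity of the heat kernels gives $\rho_t\ge-Ct^{-1/2}$, again uniformly in $j$. Now apply Fatou's lemma on $K\times(0,\infty)$. ∎

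### 2.3 The mass

Let $(N,g_N)$ be a closed manifold of dimension $n=3$ or $n=5$. Assume that its conformal Laplacian $\Delta+\frac{n-2}{4(n-1)}R$ is positive, and let $G$ be the Green kernel. We use the positive mass theorem in the following form.

**Theorem 2.3** ([SY], [Sc2], [W]; see [LP, Lemmas 6.4 and 9.7, Thm. 10.1]). *For each $y\in N$ there is a conformal metric $\varphi^{4/(n-2)}g_N$ whose Green kernel satisfies, in its normal coordinates $\eta$ centred at $y$,*

$$\tilde G(y,\eta)=c_n|\eta|^{2-n}+A+O(|\eta|),\qquad c_n>0 .$$

*The constant $A$ is nonnegative. If $A=0$, then $N$ is conformally diffeomorphic to the round sphere.*

Since $n$ is odd, $A$ can be read off in the original metric, along any curve.

**Lemma 2.4.** *Let $\gamma$ be a smooth curve with $\gamma(0)=y$ and $\gamma'(0)\ne0$. Then*

$$\operatorname*{LIM}_{r\to0}\ \tfrac12\bigl(G(y,\gamma(r))+G(y,\gamma(-r))\bigr)=\varphi(y)^2A .$$

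*Proof.* Conformal covariance gives $G(y,y')=\varphi(y)\varphi(y')\tilde G(y,y')$. In the coordinates $\eta$ we have $\gamma(r)=r\,e(r)$, with $e$ smooth and $e(0)\neq0$. Hence

$$G(y,\gamma(r))=|r|^{2-n}b(r)+\varphi(y)^2A+O(|r|),$$

where $b$ is smooth in a two-sided neighbourhood of $0$. The Taylor series of the even part of $b$ contains only even powers of $r$. As $n-2$ is odd, this part contributes no constant term. ∎

We apply the lemma with $n=3$ and a geodesic, and compare with (2.3). This shows that if $Y_g>0$, then

$$m_Y\ge0,\quad\text{and } m_Y\text{ has a zero only if } (M,g)\text{ is conformal to the round sphere.}\tag{2.9}$$

## 3 Main results

From now on $(M,g)$ is a closed connected Riemannian three-manifold.

### 3.1 The conformal Laplacian

We begin with the operator that the conformal Laplacian in dimension five induces on $M$.

**Proposition 3.1.** *Assume that $L=\Delta+\frac3{16}R$ is positive. Then $h_L(x)\ge0$ for every $x\in M$.*

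*Proof.* Fix $x$. For $r>0$ put

$$F(r):=\int_0^\infty p_t(x,x)\,\frac{e^{-r^2/4t}}{4\pi t}\,dt .$$

We insert (2.1). The first two terms can be integrated explicitly, and dominated convergence applies to the remainder. The result is

$$F(r)=\frac1{8\pi^2r^3}+\frac{a(x)}{16\pi^2r}+\frac{h_L(x)}{4\pi}+o(1),\qquad r\to0.\tag{3.1}$$

Since $L>0$, we have $p_t(x,x)\le Ct^{-3/2}e^{-ct}$ for some $c>0$. Hence $F(r)$ decays exponentially as $r\to\infty$.

Now let $T=\mathbb R^2/\ell\mathbb Z^2$ be a flat torus, and give $N=M\times T$ the product metric. The scalar curvature of $N$ is $R$. So its conformal Laplacian is $L+\Delta_T$, which is positive. The heat kernel of this operator is the product of the heat kernels of $L$ and $\Delta_T$. Therefore

$$G\bigl((x,0),(x,w)\bigr)=\sum_{k\in\mathbb Z^2}F(|w+\ell k|).$$

This function is even in $w$. We apply Theorem 2.3 and Lemma 2.4 with $n=5$ and $\gamma(r)=(x,(r,0))$. By (3.1) they give

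$$\frac{h_L(x)}{4\pi}+\sum_{k\ne0}F(\ell|k|)\ \ge\ 0 .$$

The sum tends to $0$ as $\ell\to\infty$. ∎

The coefficient in Proposition 3.1 is $\frac3{16}$, whereas that of $Y$ is $\frac18$. We remove the difference by a conformal change. This is possible everywhere except on a cap, and the cap will account for the constant $E$. We allow an additional potential, because it is needed for the case of equality.

**Theorem 3.2.** *Let $V\in C^\infty(M)$, and assume that both $Y_g+V$ and $Y_g-2V$ are positive. Then*

$$\log\det(Y_g+V)\le E .$$

*Proof.* Put $L=Y_g+V$ and $Q=Y_g-2V=\Delta+b$, where $b=R/8-2V$. By (2.4) and (2.7), the hypotheses and the conclusion are invariant under $(g,V)\mapsto(\varphi^4g,\varphi^{-4}V)$. Taking for $\varphi$ the positive ground state of $Q$, we may assume that $b>0$.

*Step 1: the conformal factor.* Fix $o\in M$. Put $r=d(o,\cdot)$ and $u=4\pi G_Q(o,\cdot)$. On $M\setminus\{o\}$ we have $u>0$, $Qu=0$ and, by (2.3),

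$$|u-1/r|\le C.\tag{3.2}$$

Choose a smooth, concave, nondecreasing function $\chi$ on $[0,\infty)$ with $\chi(s)=s$ for $s\le1$ and $\chi(s)=2$ for $s\ge3$. For small $\varepsilon>0$ put

$$\varphi_\varepsilon=\varepsilon^{-1/2}\chi(\varepsilon u),\qquad g_\varepsilon=\varphi_\varepsilon^4\,g,\qquad L_\varepsilon=Y_{g_\varepsilon}+\varphi_\varepsilon^{-4}V=:\Delta_{g_\varepsilon}+q_\varepsilon .$$

The function $\varphi_\varepsilon$ is constant near $o$, so it is smooth and positive on $M$. By (2.4) and (2.7), $L_\varepsilon>0$ and $\det L_\varepsilon=\det L$.

With $s=\varepsilon u$ we compute

$$\varepsilon^{1/2}Q\varphi_\varepsilon=b\,\bigl(\chi(s)-s\chi'(s)\bigr)-\varepsilon^2\chi''(s)\,|\nabla u|^2 .\tag{3.3}$$

Both terms on the right are nonnegative, by the concavity of $\chi$. Both vanish where $\varepsilon u\le1$. By (3.2), this includes the set $\{r\ge2\varepsilon\}$ once $\varepsilon$ is small.

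*Step 2: the density is nonnegative outside a small ball.* The scalar curvature $R_\varepsilon$ of $g_\varepsilon$ satisfies

$$\tfrac18R_\varepsilon=\varphi_\varepsilon^{-5}Y_g\varphi_\varepsilon=\varphi_\varepsilon^{-5}Q\varphi_\varepsilon+2\varphi_\varepsilon^{-4}V .$$

Solving for $\varphi_\varepsilon^{-4}V$, we find

$$q_\varepsilon=\tfrac18R_\varepsilon+\varphi_\varepsilon^{-4}V=\tfrac3{16}R_\varepsilon-\tfrac12\varphi_\varepsilon^{-5}Q\varphi_\varepsilon .$$

Thus $q_\varepsilon\le\frac3{16}R_\varepsilon$ on $M$, with equality on $\{r\ge2\varepsilon\}$. In particular $\Delta_{g_\varepsilon}+\frac3{16}R_\varepsilon\ge L_\varepsilon>0$. Proposition 3.1 and Lemma 2.2(1) now give

$$h_{L_\varepsilon}\ge0\quad\text{on }\{r\ge2\varepsilon\}.\tag{3.4}$$

*Step 3: the small ball converges to a punctured sphere.* Near $o$ we use the coordinates $\xi\mapsto\exp_o(\varepsilon\xi)$, $\xi\in\mathbb R^3$. In these coordinates $r=\varepsilon|\xi|$, and $\varepsilon^{-2}g\to|d\xi|^2$ in $C^\infty_{\rm loc}(\mathbb R^3)$.

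By (3.2), $\varepsilon u\to1/|\xi|$ uniformly. The function $\varepsilon u$ solves the rescaled equation $(\Delta_{\varepsilon^{-2}g}+\varepsilon^2b)(\varepsilon u)=0$. By elliptic regularity, the convergence therefore holds in $C^\infty_{\rm loc}(\mathbb R^3\setminus\{0\})$. On $\{|\xi|\le\frac14\}$ we have $\chi(\varepsilon u)=2$ for all small $\varepsilon$. Consequently

$$g_\varepsilon=\chi(\varepsilon u)^4\,\varepsilon^{-2}g\ \longrightarrow\ g_*:=\chi(1/|\xi|)^4\,|d\xi|^2,\qquad \varphi_\varepsilon^{-4}V=\varepsilon^2\chi(\varepsilon u)^{-4}V\ \longrightarrow\ 0,\tag{3.5}$$

both in $C^\infty_{\rm loc}(\mathbb R^3)$.

For $|\xi|\ge1$ we have $g_*=|\xi|^{-4}|d\xi|^2$, which is the Euclidean metric in the inverted coordinate $\xi/|\xi|^2$. So $g_*$ extends to a smooth metric on $S^3=\mathbb R^3\cup\{\infty\}$, conformal to the round one. Let $Y_*$ be its conformal Laplacian. By (2.5), (2.7) and (2.8),

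$$\int_{S^3}h_{Y_*}\,dv_*=-E .\tag{3.6}$$

*Step 4: passage to the limit.* Write $\Omega_\alpha=\{|\xi|\le\alpha\}$ and fix $2<\alpha<\beta$. For small $\varepsilon$, formulas (2.5) and (3.4) and Lemma 2.2(1) give

$$-\log\det L=\int_Mh_{L_\varepsilon}\,dv_\varepsilon\ \ge\ \int_{\Omega_\alpha}h_{L_\varepsilon}\,dv_\varepsilon\ \ge\ \int_{\Omega_\alpha}h^{\Omega_\beta}_{L_\varepsilon}\,dv_\varepsilon .$$

We let $\varepsilon\to0$. By (3.5) and Lemma 2.2(3),

$$-\log\det L\ \ge\ \int_{\Omega_\alpha}h^{\Omega_\beta}_{Y_*}\,dv_* .$$

Next we let $\beta\to\infty$. The Dirichlet heat kernels of $Y_*$ on $\Omega_\beta$ increase to the heat kernel on $S^3$, because $C_c^\infty(S^3\setminus\{\infty\})$ is dense in $H^1(S^3)$. Monotone convergence yields

$$-\log\det L\ \ge\ \int_{\Omega_\alpha}h_{Y_*}\,dv_* .$$

Finally we let $\alpha\to\infty$. Since $h_{Y_*}$ is bounded on $S^3$, the right-hand side tends to $-E$ by (3.6). ∎

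**Theorem 3.3.** *Assume that $Y_g\ge0$. Then*

$$\det Y_g\ \le\ \det Y_{S^3}=2^{1/4}\exp\Bigl(-\frac{3\,\zeta_R(3)}{8\pi^2}\Bigr).$$

*Equality holds if and only if $(M,g)$ is conformally diffeomorphic to the round sphere.*

*Proof.* If $Y_g$ has a kernel, then $\det Y_g=0$. Otherwise the inequality is Theorem 3.2 with $V=0$. By (2.7) and (2.8), the round conformal class gives equality.

Conversely, suppose that equality holds, and let $W\in C^\infty(M)$. For small $|\tau|$ the potential $V=\tau W$ satisfies the hypotheses of Theorem 3.2. Hence $\tau\mapsto\log\det(Y_g+\tau W)$ has a local maximum at $\tau=0$. The variation formula (2.6) gives $\int_MWm_Y\,dv=0$. Since $W$ is arbitrary, $m_Y\equiv0$, and the claim follows from (2.9). ∎

The bound improves when $M$ has finite coverings.

**Corollary 3.4.** *Assume that $Y_g\ge0$. If $M$ has a connected covering of degree $k\ge2$, then $\det Y_g<e^{E/k}$. If $M$ has connected coverings of arbitrarily large finite degree, then $\det Y_g<1$.*

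*Proof.* We may assume that $Y_g>0$. The positive ground state lifts to a covering $\tilde M$ of degree $k$, so $Y_{\tilde g}>0$ as well. By (2.5), Lemma 2.2(2) and Theorem 3.3,

$$\log\det Y_g<\frac1k\log\det Y_{\tilde g}\le\frac Ek .\tag{3.7}$$

Under the second hypothesis we can let $k\to\infty$, which gives $\log\det Y_g\le0$. A fixed nontrivial finite covering $\tilde M$ satisfies the second hypothesis too, as one sees by taking components of fibre products. Hence $\log\det Y_{\tilde g}\le0$, and the first inequality in (3.7) gives strictness. ∎

**Example.** Let $M$ be the product of a circle of length $\ell$ and the unit sphere $S^2$. Then $Y$ is the direct sum of the periodic problems

$$-\frac{d^2}{dx^2}+\omega_j^2,\qquad \omega_j=j+\tfrac12,\quad j\ge0,$$

each with multiplicity $2j+1$. By Poisson summation,

$$\operatorname{Tr}e^{-tY}=\frac{\ell}{\sqrt{4\pi t}}\sum_{k\in\mathbb Z}e^{-k^2\ell^2/4t}\sum_{j\ge0}(2j+1)e^{-t\omega_j^2}.$$

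The term $k=0$ contributes to $\zeta_Y'(0)$ a multiple of the Hurwitz value $\zeta_H(-2,\frac12)$, which is zero. The remaining terms give

$$\det Y=\prod_{j\ge0}\bigl(1-e^{-\ell\omega_j}\bigr)^{2(2j+1)} .$$

This tends to $1$ as $\ell\to\infty$. By Corollary 3.4, the supremum of $\det Y_g$ over *all* metrics on $S^1\times S^2$ with $Y_g\ge0$ is exactly $1$, and it is not attained.

Positivity of $Y$ is essential for our proof. The two hypotheses of Theorem 3.2 imply it, since $3Y=2(Y+V)+(Y-2V)$. When $Y$ has negative eigenvalues, the positive mass theorem does not apply to $M\times T$, and we do not know whether $|\det Y|$ is bounded. In odd dimensions $n\ge5$ the auxiliary manifold has dimension at least seven. There the Weyl tensor obstructs the expansion in Theorem 2.3.

### 3.2 The Laplace–Beltrami operator

At fixed volume, the round metric on $S^3$ is a local maximum of $\det'\Delta$. This was shown by Richardson [Ri] within the conformal class and by Okikiolu [Ok] among all metrics. Theorem 3.3 gives a bound which is uniform over all manifolds and all metrics of nonnegative scalar curvature.

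**Theorem 3.5.** *Assume that $R\ge0$, and let $\bar R$ be the mean value of $R$. Then*

$$\bar R\,\det{}'\Delta_g\ \le\ 8e^{1+E}=24.70\ldots$$

*Proof.* We may assume that $R\not\equiv0$. For $\tau>0$ put

$$W=R/8,\qquad L_\tau=\Delta+\tau W,\qquad f(\tau)=\log\det L_\tau .$$

Then $L_\tau>0$ and $L_1=Y_g$. By (2.6), $f'(\tau)=\int_MWm_{L_\tau}\,dv$. So $f'(1)\ge0$ by (2.9).

By (2.3), the difference $m_{L_\sigma}-m_{L_\tau}$ is the diagonal of the continuous kernel of

$$L_\sigma^{-1}-L_\tau^{-1}=(\tau-\sigma)L_\sigma^{-1}WL_\tau^{-1}.$$

Hence $f''(\tau)=-\operatorname{Tr}B_\tau^2$, where $B_\tau=L_\tau^{-1/2}WL_\tau^{-1/2}$ is a self-adjoint Hilbert–Schmidt operator. Since $L_\tau1=\tau W$, the number $1/\tau$ is an eigenvalue of $B_\tau$. Thus $f''(\tau)\le-\tau^{-2}$, which means that $f(\tau)-\log\tau$ is concave. Its tangent at $\tau=1$ and Theorem 3.3 give, for $0<\tau\le1$,

$$f(\tau)-\log\tau\ \le\ f(1)+(1-\tau)\bigl(1-f'(1)\bigr)\ \le\ E+1 .$$

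As $\tau\to0$, the lowest eigenvalue of $L_\tau$ is $\tau\bar R/8+O(\tau^2)$. The heat trace of the remaining eigenvalues converges to that of the nonzero spectrum of $\Delta$, with a uniform expansion at $t=0$ and uniform exponential decay at infinity. Therefore

$$f(\tau)-\log\tau\ \longrightarrow\ \log\bigl(\tfrac18\bar R\,\det{}'\Delta_g\bigr),$$

and the assertion follows. ∎

On the round sphere, $\bar R\det'\Delta=6\pi\exp(\zeta_R(3)/2\pi^2)=20.03\ldots$ So the constant in Theorem 3.5 exceeds the optimal one by less than 24 percent. Our argument does not decide whether the round metric maximizes $\det'\Delta$ among all metrics of the same volume.

## References

[BBV] N. Bobev, P. Bueno, Y. Vreys: *Comments on squashed-sphere partition functions.* JHEP **07** (2017), 093

[BCY] T. Branson, S.-Y. A. Chang, P. Yang: *Estimates and extremals for zeta function determinants on four-manifolds.* Commun. Math. Phys. **149** (1992), 241–262

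[BØ] T. Branson, B. Ørsted: *Conformal indices of Riemannian manifolds.* Compositio Math. **60** (1986), 261–293

[G] P. Gilkey: *Invariance theory, the heat equation, and the Atiyah–Singer index theorem.* 2nd ed., CRC Press, 1995

[KPS] I. Klebanov, S. Pufu, B. Safdi: *F-theorem without supersymmetry.* JHEP **10** (2011), 038

[LP] J. Lee, T. Parker: *The Yamabe problem.* Bull. Amer. Math. Soc. **17** (1987), 37–91

[LT] M. Lesch, J. Tolksdorf: *On the determinant of one-dimensional elliptic boundary value problems.* Commun. Math. Phys. **193** (1998), 643–660

[Lu] M. Ludewig: *Asymptotic expansions and conformal covariance of the mass of conformal differential operators.* Ann. Global Anal. Geom. **52** (2017), 237–268

[MØ] N. M. Møller, B. Ørsted: *Rigidity of conformal functionals on spheres.* Int. Math. Res. Not. (2014), 6302–6339

[Ok] K. Okikiolu: *Critical metrics for the determinant of the Laplacian in odd dimensions.* Ann. of Math. **153** (2001), 471–531

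[On] E. Onofri: *On the positivity of the effective action in a theory of random surfaces.* Commun. Math. Phys. **86** (1982), 321–326

[OPS] B. Osgood, R. Phillips, P. Sarnak: *Extremals of determinants of Laplacians.* J. Funct. Anal. **80** (1988), 148–211

[Ør] B. Ørsted: *Conformal symmetries in geometry and harmonic analysis.* arXiv:2603.11036 (2026)

[PR] T. Parker, S. Rosenberg: *Invariants of conformal Laplacians.* J. Differential Geom. **25** (1987), 199–222

[Ri] K. Richardson: *Critical points of the determinant of the Laplace operator.* J. Funct. Anal. **122** (1994), 52–83

[Sc1] R. Schoen: *Conformal deformation of a Riemannian metric to constant scalar curvature.* J. Differential Geom. **20** (1984), 479–495

[Sc2] R. Schoen: *Variational theory for the total scalar curvature functional for Riemannian metrics and related topics.* Lecture Notes in Math. **1365**, Springer, 1989, 120–154

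[SY] R. Schoen, S.-T. Yau: *On the proof of the positive mass conjecture in general relativity.* Commun. Math. Phys. **65** (1979), 45–76

[W] E. Witten: *A new proof of the positive energy theorem.* Commun. Math. Phys. **80** (1981), 381–402
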